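```latex
\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title[Nonexistence of global weak solutions]{Nonexistence of global weak
solutions to reaction-diffusion systems with detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is shown that reaction-diffusion systems with reversible mass-action kinetics
may have no global weak solution. The counterexample consists of finitely many
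reactions that conserve mass and satisfy the detailed-balance condition. It has
constant diffusion coefficients, no-flux boundary conditions, and smooth positive
initial data, and it exists in every space dimension. The $L^1$ norm of the
reaction terms diverges in finite time, at least at a prescribed algebraic rate.
Consequently, renormalized solutions are generally not weak solutions, which
settles a question of J.~Fischer. The proof combines an explicit singular solution,
Krivine's Positivstellensatz, and a self-similar mechanism that turns a finite
supply of reactant into an infinite reaction flux.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Reversible chemical reactions in a diffusive medium lead to parabolic systems whose
source terms are polynomials of arbitrarily high degree. The free energy of such a
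system decreases in time, but the resulting bounds are too weak to show that
these polynomials are integrable. Fischer \cite{Fis15} bypassed this difficulty by
constructing global {\em renormalized} solutions, which satisfy the equations only
after large densities have been cut off. Chen and J\"ungel \cite{ChJu17} carried
his construction over to cross-diffusion systems. It has remained open whether the
renormalization is really needed, or whether these solutions are ordinary weak
solutions for which the right estimate has not been found. We prove that it is
needed, already for linear diffusion in one space dimension.

To be precise, we consider the equations
\begin{equation}\label{1.eq}
  \pa_t u_i - a_i\Delta u_i = f_i(u)\quad\mbox{in }\Omega,\ t>0,\ i=1,\ldots,n,
\end{equation}
for the concentrations $u=(u_1,\ldots,u_n)$ in a bounded domain $\Omega\subset\R^d$,
together with
\begin{equation}\label{1.bic}
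  \na u_i\cdot\nu=0\quad\mbox{on }\pa\Omega,\quad
  u_i(\cdot,0)=u_i^0\quad\mbox{in }\Omega,\ i=1,\ldots,n.
\end{equation}
Here, the $a_i>0$ are constants and $\nu$ is the outer normal. The source terms
come from finitely many reversible reactions $\alpha^r\rightleftharpoons\beta^r$
through the law of mass action,
\begin{equation}\label{1.f}
  f(u) = \sum_{r} c_r\big(u^{\alpha^r}-u^{\beta^r}\big)(\beta^r-\alpha^r),
  \quad c_r>0,\ \alpha^r,\beta^r\in\N_0^n,
\end{equation}
where $u^\alpha=u_1^{\alpha_1}\cdots u_n^{\alpha_n}$. The forward and backward rate
constants agree, so the detailed-balance condition holds at $u=(1,\ldots,1)$.
In particular, $\sum_i f_i(u)\log u_i\le 0$, which is the assumption on the reactions
in \cite{ChJu17,Fis15}. Positive classical solutions satisfy
\begin{equation}\label{1.epi}
  \frac{d}{dt}\int_\Omega\sum_{i=1}^n u_i(\log u_i-1)dx
  + \int_\Omega\bigg(4\sum_{i=1}^n a_i|\na\sqrt{u_i}|^2
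  + \sum_r c_r\big(u^{\alpha^r}-u^{\beta^r}\big)
  \log\frac{u^{\alpha^r}}{u^{\beta^r}}\bigg)dx = 0.
\end{equation}
The last term bounds the flux of a reaction wherever $u^{\alpha^r}/u^{\beta^r}$
stays away from one. Thus, integrability can only be lost through reactions that are
very fast and, at the same time, very close to equilibrium.

We recall what is known; see \cite{Pie10} for a survey of the earlier work. For
systems with control of mass, an a priori bound for $f(u)$ in $L^1$ implies the
existence of global weak solutions \cite{Pie03}. Duality estimates provide such a
bound for quadratic reactions \cite{DFPV07}, and for reactions of higher order if the
diffusion coefficients are close to each other \cite{CDF14}. Quadratic systems are
now known to possess global classical solutions \cite{CGV19,FMT20,Sou18} (see
\cite{BDD26} for a short proof in the case of four species and $d\le3$), and so do
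cubic systems in one dimension \cite{STY23}. Without restrictions on the order, the
available theory is that of renormalized solutions. It comprises global existence
\cite{Fis15} and weak-strong uniqueness \cite{Fis17}, and it has been extended to
cross diffusion \cite{ChJu17,ChJu19}, to nonisothermal models \cite{FHKM22}, and to
interface problems \cite{HoTa26}. Global classical solutions for networks of high
order were obtained in \cite{AKT26}, with high probability, after adding transport
noise. In the opposite direction, Pierre and Schmitt \cite{PiSc97,PiSc23} found
mass-dissipating systems whose solutions become unbounded in finite time. Such a
blowup does not by itself prevent the continuation as a weak solution \cite{Pie10}.
Fischer \cite[Section 2]{Fis17} asked whether the reaction terms of a renormalized
solution can fail to be integrable, allowing for any locally Lipschitz continuous,
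entropy-dissipating $f$. We show that this happens within the class \eqref{1.f}.

Our example has the following properties.
\begin{enumerate}[label={\rm (H\arabic*)},leftmargin=12mm,itemsep=4pt]
\item Domain: $\Omega=(0,\pi)$ if $d=1$, and $\Omega=(0,\pi)\times\Omega'$ with a
bounded Lipschitz domain $\Omega'\subset\R^{d-1}$ if $d\ge2$.
\item Reaction terms: $f$ is a finite sum of the form \eqref{1.f}.
\item Mass conservation: there are $m_1,\ldots,m_n\in\N$ such that
$\sum_i m_i\alpha_i^r=\sum_i m_i\beta_i^r$ for all $r$.
\item Initial data: $u_i^0\in C^\infty(\overline\Omega)$, $u_i^0>0$ in
$\overline\Omega$, and $\na u_i^0\cdot\nu=0$ on $\pa\Omega$.
\end{enumerate}

The two notions of solution are taken from \cite{Fis15,Fis17}.

\begin{definition}[Renormalized and weak solutions]
Let $u_i\ge0$ satisfy $u_i\in L^\infty(0,t;L^1(\Omega))$ and
$\sqrt{u_i}\in L^2(0,t;H^1(\Omega))$ for all $t>0$, and consider the identity
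\begin{align}
  -\int_0^\infty&\int_\Omega\xi(u)\pa_t\phi\,dxdt
  - \int_\Omega\xi(u^0)\phi(\cdot,0)dx \label{1.renorm} \\
  &= \sum_{i=1}^n\int_0^\infty\int_\Omega\Big(-a_i\na u_i\cdot
  \na\big(\pa_i\xi(u)\phi\big) + \pa_i\xi(u)f_i(u)\phi\Big)dxdt \nonumber
\end{align}
for all $\phi\in C_0^\infty(\overline\Omega\times[0,\infty))$. The function $u$ is a
{\em renormalized solution} to \eqref{1.eq}-\eqref{1.bic} if \eqref{1.renorm} holds
for every $\xi\in C^\infty([0,\infty)^n)$ with compactly supported gradient. It is a
{\em global weak solution} if $f(u)\in L^1(\Omega\times(0,t))$ for all $t>0$ and
\eqref{1.renorm} holds for $\xi(u)=u_i$, $i=1,\ldots,n$.
\end{definition}

We can now state our result.

\begin{theorem}[Nonexistence of global weak solutions]\label{thm.main}
Let (H1) hold and let $p>0$, $n=70$, and $T=1/2$. There exist $a_1,\ldots,a_n>0$,
reaction terms $f$, and initial data $u^0$ satisfying (H2)-(H4) with the following
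properties.

{\rm (i)} Problem \eqref{1.eq}-\eqref{1.bic} has a positive solution
$u\in C^\infty(\overline\Omega\times[0,T))$, and there is $c>0$ such that
\begin{equation}\label{1.div}
  \int_0^t\int_\Omega|f(u)|\,dxds \ge \frac{c}{(T-t)^{p}}
  \quad\mbox{for all }t<T\mbox{ close to }T.
\end{equation}

{\rm (ii)} Renormalized solutions exist for all time, and each of them satisfies
$f(u)\notin L^1(\Omega\times(0,T))$.

{\rm (iii)} Problem \eqref{1.eq}-\eqref{1.bic} has no global weak solution.
\end{theorem}

The system has two parts. The first one, with 64 species, has an explicit solution
that blows up at one point but has integrable reaction terms. It supplies the
catalysts for the second part, whose six species stay bounded and are responsible
for \eqref{1.div}. The construction proceeds in four steps.

{\em Step 1: A singular profile.} Let $q=T-t+\cos^2x$. We write down four
concentrations of size $q^{-\kappa}$, with small $\kappa>0$, whose source terms
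conserve mass and strictly decrease the number of molecules. At high concentrations,
a reaction that decreases the number of molecules runs almost irreversibly.
These four species can therefore serve as a fuel.

{\em Step 2: Realization by reversible reactions.} The fuel is used to force further
species to take prescribed values. These may oscillate at a rate $q^{-M-1}$ with $M$
as large as we wish, provided that their concentrations are small enough.
The rate coefficients needed for this purpose are explicit positive functions.
Krivine's Positivstellensatz turns them into polynomials with nonnegative coefficients
in the concentrations, that is, into catalytic mass-action reactions. The result is
an exact solution to a closed system of type \eqref{1.f}.

{\em Step 3: A growing subsolution.} Let $v_1$ and $v_2$ be the small deviations of a
slowly and a rapidly diffusing species from equilibrium. We use one reaction that
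converts a unit of $v_1$ into two units of $v_2$, and another that converts a unit
of $v_2$ into two units of $v_1$. The first one runs forward only if $v_1>2v_2$, the
second one only if $v_2>2v_1$. For a pulse that spreads from a point, the first
condition holds in the center and the second one in the tails. If the catalysts are
placed accordingly, the $L^1$ norm of the pulse grows like $t^\theta$ for some
$\theta>0$. This is consistent with \eqref{1.epi}, since the $L^2$ norm decays.

{\em Step 4: The limit $t\to T$.} The catalysts release one pulse at each of the times
$t_j=T-(2\pi j)^{-1/M}$. The $j$th pulse takes an amount of order $j^{-1-1/M}$ from a
reservoir, which is therefore never exhausted. It is amplified by a factor of order
$j^\theta$ before the next one starts. The total flux diverges if $M\theta\ge1$.

The idea of prescribing a singular solution first and finding the nonlinearity
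afterwards is that of Pierre and Schmitt \cite{PiSc97,PiSc23}, and Step 1 is a variant
of their examples. Closing a list of functions under differentiation to obtain
polynomial equations is classical \cite{Ker81}, and fuel species are commonly used to
approximate prescribed kinetics \cite{SSW10}. The main new ingredient is the
amplification in Steps 3 and 4, which separates the reaction flux from the entropy
production. We have not tried to minimize the number of species. The order of the
reactions is finite but large, and we do not compute it. Theorem \ref{thm.main} makes
no statement about special networks, such as a single reaction, or about the
density-dependent diffusion coefficients of \cite{ChJu17}.

The four steps are carried out in Sections \ref{sec.profile}, \ref{sec.real},
\ref{sec.sub}, and \ref{sec.limit}, respectively. The last section ends with the
proof of Theorem \ref{thm.main}.

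%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A singular profile}\label{sec.profile}

Until the proof of Theorem \ref{thm.main}, we work in one dimension. Let $T=1/2$,
$\Sigma=[0,\pi]\times[0,T)$, and $\LL_a=\pa_t-a\pa_x^2$. For $\ell\in\N$ and
$\kappa=1/(2\ell)$, we introduce the functions
$$
  y=\cos x,\quad \tau=T-t,\quad q=\tau+y^2,\quad \mu=q^\kappa,\quad
  w=\frac{y}{\sqrt q}.
$$
On $\Sigma$, we have $0<q\le3/2$ and $|w|<1$. Every smooth function of $(y,t)$
satisfies the no-flux conditions, and on such functions,
$\pa_x^2=(1-y^2)\pa_y^2-y\pa_y$. Furthermore,
\begin{gather}
  q=\mu^{2\ell},\quad y=\mu^\ell w,\quad \tau=\mu^{2\ell}(1-w^2), \label{2.coord} \\
  \pa_t\mu=-\frac{\kappa\mu}{q},\quad \pa_tw=\frac{w}{2q},\quad
  \pa_y\mu=\frac{2\kappa\mu w}{\sqrt q},\quad \pa_yw=\frac{1-w^2}{\sqrt q}.
  \label{2.der}
\end{gather}
Let $\B_0=\R[\mu,w]$ be the algebra of polynomials in $\mu$ and $w$. These formulas
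show that for $b\in\Z$,
\begin{equation}\label{2.order}
  \pa_y:\mu^b\B_0\to\mu^{b-\ell}\B_0,\qquad
  \pa_t,\ \pa_x^2:\mu^b\B_0\to\mu^{b-2\ell}\B_0.
\end{equation}

For the argument in Section \ref{sec.real}, our inequalities have to hold on a set
that is larger than the range of $(\mu,w)$, namely on the compact set
$$
  K_0=\big\{(\mu,w)\in\R^2:\ \mu\ge0,\ \mu^{2\ell}\le2,\ |w|\le w_*\big\},
  \quad w_*^2=\tfrac54.
$$
There, $q$, $y$, and $\tau$ are defined by \eqref{2.coord}, so that $y^2\le5/2$ and
$\tau\ge-1/2$ on $K_0$. We write $|\alpha|=\sum_i\alpha_i$.

\begin{lemma}\label{lem.profile}
There exist $\ell,m_*\in\N$, numbers $a_1,\ldots,a_4>0$, polynomials
$\widehat U_1,\ldots,\widehat U_4,\Phi_1,\Phi_2,\Phi_3\in\B_0$ that are positive on
$K_0$, and vectors $\alpha^r,\beta^r\in\N_0^4$ with
$$
  |\alpha^r|>|\beta^r|,\quad (1,1,m_*,m_*)\cdot(\beta^r-\alpha^r)=0,\quad r=1,2,3,
$$
such that the functions $U_i=\widehat U_i/\mu$ satisfy
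\begin{equation}\label{2.U}
  \LL_{a_i}U_i = \mu^{-2\ell-1}\sum_{r=1}^3\Phi_r\,(\beta_i^r-\alpha_i^r),
  \quad i=1,\ldots,4.
\end{equation}
\end{lemma}

\begin{proof}
We call $S\in\mu^{-1}\B_0$ admissible if $\mu S>0$ on $K_0$. If $S$ and $W$ are
admissible, there are $0<a<a'$ with $a\mu S<\mu W<a'\mu S$ on $K_0$. Then
$U=(a'S-W)/(a'-a)$ and $U'=(W-aS)/(a'-a)$ are admissible, and
\begin{equation}\label{2.split}
  \LL_aU+\LL_{a'}U'=\pa_tS-\pa_x^2W.
\end{equation}

{\em Step 1.} For $\Lambda_0>0$, set $\Psi=(y^2-\tau)/\mu$ and
$$
  S=\frac{10(2-w^2)}{\mu}+\Lambda_0(1+\tau),\quad W=\frac{1+w^2}{\mu},\quad
  S'=\pa_x^2\Psi+\Lambda_0,\quad W'=\pa_t\Psi.
$$
The functions $S$ and $W$ are admissible, $S',W'\in\mu^{-1}\B_0$, and
$\pa_tS'=\pa_x^2W'$. We compute from \eqref{2.der} that on $K_0$,
\begin{align*}
  \mu q\,\pa_tS &= -10w^2+O(\kappa)-\Lambda_0\mu q, &
  \mu q\,\pa_x^2W &= 2-10w^2+8w^4+O(\kappa)+O(q), \\
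  \mu W' &= 1+O(\kappa), &
  \mu S' &= 2+O(\kappa)+O(q)+\Lambda_0\mu,
\end{align*}
with absolute constants in the error terms. We fix $\ell\ge2$ so large that each term
$O(\kappa)$ has modulus at most $1/2$. The terms $O(q)$ are harmless for small $q$,
and elsewhere they are dominated by the terms containing $\Lambda_0$ if $\Lambda_0$
is large. For such $\Lambda_0$, the functions $S'$ and $W'$ are admissible and
\begin{equation}\label{2.diss}
  \mu q(\pa_tS-\pa_x^2W)<0\quad\mbox{on }K_0.
\end{equation}

{\em Step 2.} Let $U_1,U_2,a_1,a_2$ be obtained from the pair $(S,W)$ as in
\eqref{2.split}. For large $\Lambda_1$, the functions $\Lambda_1S'-S$ and
$\Lambda_1W'-W$ are admissible. From this pair, we obtain in the same way
$\widetilde U_3,\widetilde U_4,a_3,a_4$. Set $m_*=2$, $U_i=\widetilde U_i/m_*$ for
$i=3,4$, and $F_i=\mu q\LL_{a_i}U_i\in\B_0$ for $i=1,\ldots,4$. Since
$\pa_tS'=\pa_x^2W'$, it follows from \eqref{2.split} and \eqref{2.diss} that
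$$
  F_1+F_2+m_*(F_3+F_4)=0,\qquad \sum_{i=1}^4F_i=\frac12(F_1+F_2)<0\quad\mbox{on }K_0.
$$

{\em Step 3.} The vectors $F/|\sum_iF_i|$, evaluated on $K_0$, form a compact subset
of the two-dimensional plane
$\{\gamma\in\R^4:(1,1,m_*,m_*)\cdot\gamma=0,\ \sum_i\gamma_i=-1\}$. This subset lies
in the interior of a triangle with rational vertices. Let
$\gamma^1,\gamma^2,\gamma^3\in\Z^4$ be positive multiples of the vertices. They are
linearly independent, and $F=\sum_r\Phi_r\gamma^r$, where the $\Phi_r$ are linear
functions of $F$ and positive on $K_0$. It remains to write
$\gamma^r=\beta^r-\alpha^r$ with $\alpha^r,\beta^r\in\N_0^4$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Realization by reversible reactions}\label{sec.real}

Let $k(u)=\sum_\lambda c_\lambda u^\lambda$ be a polynomial with nonnegative
coefficients. Then
$$
  k(u)(u^\alpha-u^\beta)(\beta-\alpha)
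$$
is of the form \eqref{1.f}, since it is generated by the reactions
$\lambda+\alpha\rightleftharpoons\lambda+\beta$ with rate constants $c_\lambda$.
We refer to this term as the reaction $\alpha\rightleftharpoons\beta$ with
{\em coefficient} $k(u)$ and {\em flux} $k(u)(u^\alpha-u^\beta)$. The factor $k(u)$
describes catalysts; it does not alter the reaction vector $\beta-\alpha$.

The following form of Krivine's Positivstellensatz \cite{Kri64} is a special case of
the representation theorem for Archimedean preprimes \cite[Section 5.4]{Mar08}.

\begin{lemma}[Krivine]\label{lem.krivine}
Let $g_1,\ldots,g_k,h_1,\ldots,h_l$ be real polynomials in $Y=(Y_1,\ldots,Y_s)$.
Assume that, for some $C_0>0$, all the polynomials $C_0\pm Y_i$ occur among the $g_j$.
If a polynomial is strictly positive on the set
$\{Y\in\R^s:g_1,\ldots,g_k\ge0,\ h_1=\cdots=h_l=0\}$, then it is equal, modulo the
ideal generated by $h_1,\ldots,h_l$, to a polynomial in $g_1,\ldots,g_k$ with
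nonnegative coefficients.
\end{lemma}

For $M\in\N$, we define on $\Sigma$ the functions
\begin{equation}\label{3.sig}
  \Theta=q^{-M},\quad \rho=q^{M+1},\quad \sigma=\frac{\rho}{M}\sin\Theta,\quad
  R=\sqrt{y^4+\sigma^2+\rho^4},\quad
  \omega=\frac{(y^2,\sigma,\rho^2)}{R}\in\Sph^2.
\end{equation}
The next lemma produces catalysts that are built from these functions.

\begin{lemma}\label{lem.real}
Let $M\in\N$. There exists a system \eqref{1.eq} with 64 species, satisfying (H2) and
(H3), that has a positive solution on $\Sigma$ with the following properties.
Its components are smooth functions of $(y,t)$. The functions $\rho^{-2}$,
$\omega_3$, and $g(\omega)$, for every polynomial $g$ that is positive on $\Sph^2$,
are polynomials with nonnegative coefficients in these components.
\end{lemma}

\begin{proof}
{\em Step 1: The variables.} Let $\B_1$ be the algebra generated by $\mu$, $w$,
$\cos\Theta$, $\sin\Theta$, and $\omega_1,\omega_2,\omega_3$. With
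$V=(y^2,\sigma,\rho^2)$ and $\pa\in\{\pa_t,\pa_y\}$, we have
$$
  R=\omega\cdot V,\quad \frac1R=\frac{\omega_3}{\rho^2},\quad
  \pa\omega=\frac{\pa V-(\omega\cdot\pa V)\omega}{R},\quad
  \pa\omega_3=\omega_3\bigg(\frac{2\pa\rho}{\rho}-\frac{\omega\cdot\pa V}{R}\bigg).
$$
Since $\rho$ and $\Theta$ are integer powers of $\mu$, the algebra
$\bigcup_{b\in\Z}\mu^b\B_1$ is invariant under $\pa_t$ and $\pa_y$. By
\eqref{2.order} and the product rule, there is an integer $N\ge2\ell$ such that for
all $b\in\Z$,
\begin{equation}\label{3.N}
  \LL_1(\mu^bg)\in\mu^{b-N}\B_1\quad\mbox{for }
  g\in\{\cos\Theta,\sin\Theta,\omega_1,\omega_2\},\qquad
  \LL_1(\mu^b\omega_3)\in\mu^{b-N}\omega_3\B_1.
\end{equation}

We use the notation of Lemma \ref{lem.profile} and set
$$
  m=N+4\ell(M+1),\quad \alpha^0=m\alpha^1,\quad \beta^0=m\beta^1,\quad
  \nu_r=|\alpha^r|-|\beta^r|.
$$
Then $\nu_r\ge1$, $\nu_0\ge m$, and $\mu^m=\mu^N\rho^2$. The first four species are
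$u_i=\Lambda U_i$, $i=1,\ldots,4$, where the large number $\Lambda$ will be fixed at
the end. In this proof, $u=(u_1,\ldots,u_4)$. For $r=0,\ldots,3$, we have
\begin{equation}\label{3.zeta}
  \frac{1}{u^{\alpha^r}-u^{\beta^r}}=\Big(\frac\mu\Lambda\Big)^{|\alpha^r|}\zeta_r,
  \quad\mbox{where }\frac{1}{\zeta_r}
  =\widehat U^{\alpha^r}-\Big(\frac\mu\Lambda\Big)^{\nu_r}\widehat U^{\beta^r}\in\B_0.
\end{equation}
We also set $\zeta_4=1/\widehat U_1$. There is $\Lambda_*$ such that
$\zeta_0,\ldots,\zeta_4$ lie between two positive constants on $K_0$, uniformly in
$\Lambda\ge\Lambda_*$. Define
$$
  Y=(\mu,w,\zeta_0,\ldots,\zeta_4,\cos\Theta,\sin\Theta,\omega_1,\omega_2,\omega_3).
$$
This maps $\Sigma$ into the compact set $K\subset\R^{12}$ that is described by
$(\mu,w)\in K_0$, by the five polynomial equations $\zeta_r\cdot(1/\zeta_r)=1$, and by
$(Y_8,Y_9)\in\Sph^1$, $(Y_{10},Y_{11},Y_{12})\in\Sph^2$. We choose $C_0$, independent
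of $\Lambda\ge\Lambda_*$, such that $|Y_i|\le C_0-1$ on $K$.

Let $\B=\R[Y]$. Each polynomial in $\B$ defines a function on $K$ and a function on
$\Sigma$. Below, identities are meant on $\Sigma$, while bounds on $K$ refer to the
displayed polynomial. Since $\pa\zeta_r=-\zeta_r^2\pa(1/\zeta_r)$, property
\eqref{2.order} implies that
\begin{equation}\label{3.Lzeta}
  \LL_1(\mu^b\zeta_r)\in\mu^{b-2\ell}\B,
\end{equation}
with polynomials whose degrees and coefficients are bounded uniformly in
$\Lambda\ge\Lambda_*$.

{\em Step 2: The remaining species.} We add 30 pairs of species with concentrations
$$
  X=\eps\mu^bP,\qquad X'=1-X.
$$
Both members of a pair have the same diffusion coefficient $a$. The data are as
follows.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|c|c|c|c}
type & $P$ & $b$ & $a$ & $e$ \\ \hline
I & $C_0\pm Y_i$, $i=1,\ldots,12$ & $N$ & $1$ & $0$ \\
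I & $1$ & $1$ & $1$ & $2\ell-1$ \\
I & $\zeta_4$ & $0$ & $1$ & $2\ell$ \\
II & $2-q$ & $0$ & $1/10$ & $0$ \\
II & $w_*\pm w$ & $\ell$ & $10$ & $\ell$ \\
III & $\omega_3$ & $N$ & $1$ & $0$
\end{tabular}
\end{center}
For small $\eps>0$, independent of $\Lambda$, all these concentrations are positive
on $\Sigma$. By \eqref{2.order}, \eqref{3.N}, and \eqref{3.Lzeta}, each row satisfies
\begin{equation}\label{3.LX}
  \LL_aX=\eps\mu^{-e}Q\quad\mbox{with }Q\in\B,\qquad 0\le e\le2\ell,\quad b+e\le N,
\end{equation}
and $Q$ is bounded on $K$ uniformly in $\Lambda$.

Let $\PP$ be the set of functions on $\Sigma$ that are polynomials with nonnegative
coefficients in the 64 concentrations. It is closed under sums and products. It
contains $\mu$ and $\mu^{-1}=u_1\zeta_4/\Lambda$, hence all functions $P$ in the table.
Thus, it contains the left-hand sides of the inequalities
$\mu\ge0$, $2-q\ge0$, $w_*\pm w\ge0$, and $C_0\pm Y_i\ge0$, which together with the
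above equations define $K$. Lemma \ref{lem.krivine} yields
\begin{equation}\label{3.pos}
  g\in\B,\ g>0\mbox{ on }K\quad\Longrightarrow\quad
  \mu^bg\in\PP\quad\mbox{for all }b\in\Z.
\end{equation}
In particular, $\PP$ contains the functions named in the lemma and the functions
$1/(u^{\alpha^r}-u^{\beta^r})$ from \eqref{3.zeta}. It remains to find reactions with
coefficients in $\PP$ for which our concentrations solve \eqref{1.eq}.

{\em Step 3: Gain and loss terms.} For type I, $P$ is bounded from below on $K$ by a
positive constant. For type II, $P\ge0$ on $K$, and we claim that $Q>0$ where $P=0$.
Indeed, if $P=2-q$, then
$$
  Q=1+\tfrac1{10}(2-4y^2)\ge\tfrac15\quad\mbox{on }K_0.
$$
If $P=w_*\pm w$, then $X=\eps(w_*\sqrt q\pm y)$ and
$$
  Q=-\frac{w_*}{2}-10\big(w_*(1-y^2)(1-w^2)-qw(w_*w\pm1)\big).
$$
At $w=\mp w_*$, we use $w_*^2-1=1/4$ and $1-y^2+q=1+\tau\ge1/2$ to find that
$$
  Q=w_*\Big(-\frac12+\frac{10}{4}(1+\tau)\Big)>0.
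$$
By compactness, for every large $C_1$, independent of $\Lambda$, the polynomial
$Q+C_1P$ has a uniform positive lower bound on $K$ for the types I and II.
For type III, \eqref{3.N} gives $\LL_1X=\eps\omega_3\widetilde Q$ with
$\widetilde Q\in\B$. Since $\omega_3R=\rho^2$ on $\Sigma$, we may choose
$Q=\rho^2+\omega_3(\widetilde Q-\omega\cdot V)$ in \eqref{3.LX}. Then
\begin{equation}\label{3.III}
  Q+C_1P=\rho^2+\omega_3\big(\widetilde Q-\omega\cdot V+C_1\big),
\end{equation}
and we fix $C_1$ so large that the last bracket is positive on $K$ as well.

For each pair, we define
$$
  A=\eps\mu^{-e}(Q+C_1P),\qquad B=C_1\mu^{-b-e}-A,\qquad E=\eps^2\rho^2.
$$
Then
\begin{equation}\label{3.AB}
  AX'-BX=A-C_1\mu^{-b-e}X=\LL_aX=-\LL_aX'.
\end{equation}
Moreover,
\begin{align*}
  A-E &= \eps\mu^{-e}\big(Q+C_1P-\eps\mu^e\rho^2\big), \\
  B-E &= \mu^{-b-e}\big(C_1-\eps\mu^b(Q+C_1P)-\eps^2\mu^{b+e}\rho^2\big).
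\end{align*}
We fix $\eps\in(0,1)$, independent of $\Lambda$, so small that the second bracket is
positive on $K$ for all types and the first one for the types I and II. Using
\eqref{3.pos}, and \eqref{3.III} for type III, we conclude that
\begin{equation}\label{3.ABE}
  A-E\in\PP,\qquad B-E\in\PP\quad\mbox{for all 30 pairs}.
\end{equation}

{\em Step 4: Reactions for the pairs.} Let
$$
  \psi=\frac{u^{\beta^0}}{u^{\alpha^0}-u^{\beta^0}}
  =\Big(\frac\mu\Lambda\Big)^{\nu_0}\widehat U^{\beta^0}\zeta_0.
$$
For each pair, we introduce three reactions, in which $\alpha^0$ and $\beta^0$ are
complexes of the first four species:
\begin{align*}
  \alpha^0+X' &\rightleftharpoons \beta^0+X
  &&\mbox{with coefficient }\ (A-E)/(u^{\alpha^0}-u^{\beta^0}), \\
  \alpha^0+X &\rightleftharpoons \beta^0+X'
  &&\mbox{with coefficient }\ (B-E)/(u^{\alpha^0}-u^{\beta^0}), \\
  X' &\rightleftharpoons X
  &&\mbox{with coefficient }\ E-\psi(A+B-2E).
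\end{align*}
The first two coefficients belong to $\PP$ by \eqref{3.ABE}. The third one equals
$$
  \rho^2\big(\eps^2(1+2\psi)-C_1\psi\rho^{-2}\mu^{-b-e}\big).
$$
As $\nu_0\ge m$ and $b+e\le N$, the function $\psi\rho^{-2}\mu^{-b-e}$ belongs to $\B$
and is of size $O(1/\Lambda)$ on $K$. By \eqref{3.pos}, the third coefficient belongs
to $\PP$ if $\Lambda$ is large. The three fluxes are
\begin{gather*}
  J_1=(A-E)\big(X'+\psi(X'-X)\big),\qquad J_2=(B-E)\big(X-\psi(X'-X)\big), \\
  J_3=\big(E-\psi(A+B-2E)\big)(X'-X).
\end{gather*}
The species $X$ is produced at the rate $J_1-J_2+J_3=AX'-BX$, and $X'$ at the opposite
rate. In view of \eqref{3.AB}, the equations for $X$ and $X'$ are satisfied.

{\em Step 5: Reactions for the fuel.} The reactions of Step 4 contribute
$J(\beta^1-\alpha^1)$ to the equations for $u_1,\ldots,u_4$, where $J$ is $m$ times the
sum over all pairs of
$$
  J_1+J_2=(A-E)X'+(B-E)X+\psi(A-B)(X'-X).
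$$
The first two terms belong to $\mu^{-e}\B$ and the last one to $\B$. Hence,
$\mu^{2\ell}J\in\B$, and this polynomial is bounded on $K$ uniformly in $\Lambda$.
For $r=1,2,3$, we add the reaction $\alpha^r\rightleftharpoons\beta^r$ with coefficient
$$
  \frac{\mu^{-2\ell-1}}{u^{\alpha^r}-u^{\beta^r}}
  \big(\Lambda\Phi_r-\delta_{r1}\mu^{2\ell+1}J\big),
$$
where $\delta_{r1}$ is the Kronecker symbol. We fix $\Lambda$ so large that the
requirement of Step 4 is met and these three brackets are positive on $K$. Then the
coefficients belong to $\PP$. The total source term of $(u_1,\ldots,u_4)$ becomes
$\Lambda\mu^{-2\ell-1}\sum_r\Phi_r(\beta^r-\alpha^r)$, which equals
$(\LL_{a_i}u_i)_{i=1,\ldots,4}$ by \eqref{2.U}.

Finally, we replace each coefficient by a polynomial with nonnegative coefficients in
the 64 concentrations that represents it. This gives an autonomous system satisfying
(H2), which is solved by our concentrations. Property (H3) holds with the masses
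$1,1,m_*,m_*$ for the first four species and mass one for all others.
\end{proof}

\begin{remark}\rm
The source terms of these 64 species are bounded by $Cq^{-1-\kappa}$, which is
integrable over $\Sigma$ because $\kappa<1/2$. So this singularity alone does not
give \eqref{1.div}.
\qed
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A growing subsolution}\label{sec.sub}

Let $D_1=1$ and $D_2=9$. We look for subsolutions
$s^{\theta-1/2}\varphi_i(x/\sqrt s)$ to a linear system with diffusion coefficients
$D_1,D_2$ and rate coefficients $\bar k_i(x/\sqrt s)/s$, where $s$ denotes time.
The $L^1$ norm of such a function grows like $s^\theta$. We write
$\varphi^+=\max\{\varphi,0\}$.

\begin{lemma}\label{lem.sub}
There exist $\theta\in(0,1/2)$, $Z>4$, $\delta_*>0$, and smooth even functions
$\varphi_1,\varphi_2\le1$ and $\bar k_1,\bar k_2\ge0$ with the following properties:
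$\varphi_i>0$ on $[-4,4]$, $\varphi_i(\pm Z)<0$, $\bar k_1=\bar k_2=0$ on $[1,3]$,
and on $[-Z,Z]$,
\begin{equation}\label{4.sub}
\begin{aligned}
  \Big(\theta-\frac12\Big)\varphi_1-\frac z2\varphi_1'-D_1\varphi_1''+\delta_*
  &\le -\bar k_1(\varphi_1^+-2\varphi_2^+)+2\bar k_2(\varphi_2^+-2\varphi_1^+), \\
  \Big(\theta-\frac12\Big)\varphi_2-\frac z2\varphi_2'-D_2\varphi_2''+\delta_*
  &\le 2\bar k_1(\varphi_1^+-2\varphi_2^+)-\bar k_2(\varphi_2^+-2\varphi_1^+).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The Gaussians $g_i(z)=(4\pi D_i)^{-1/2}\exp(-z^2/(4D_i))$ satisfy
$g_1/g_2=3\exp(-2z^2/9)$. Therefore,
\begin{equation}\label{4.gauss}
  g_1>2g_2\quad\mbox{for }|z|\le1,\qquad g_2>2g_1\quad\mbox{for }3\le|z|\le4.
\end{equation}
Let $b_1,b_2\ge0$ be smooth even functions with unit integral and compact supports in
$\{|z|<1\}$ and $\{3<|z|<4\}$, respectively. The even functions
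$$
  H_1=-b_1+2b_2-g_1,\qquad H_2=2b_1-b_2-g_2
$$
have zero integral. We set
$$
  \varphi_i=g_i(1-2\theta h_i),\qquad
  h_i(z)=\int_0^z\frac{1}{D_ig_i(z')}\int_0^{z'}H_i(z'')dz''dz'.
$$
Since $D_ig_i'+zg_i/2=0$, it holds that $-(D_i\varphi_i'+z\varphi_i/2)'=2\theta H_i$.
For $z\ge4$, we have $\int_0^zH_i=\int_z^\infty g_i$, so $zh_i'(z)\to2$ as
$z\to\infty$. Hence, the even function $h_i$ is bounded from below and tends to
$+\infty$.

We choose $\theta\in(0,1/2)$ so small that $\varphi_i\le\frac32g_i\le1$ on $\R$,
$\varphi_i>0$ on $[-4,4]$, and \eqref{4.gauss} holds with $\varphi_i$ in place of
$g_i$. Then we choose $Z>4$ with $\varphi_1(Z)<0$, $\varphi_2(Z)<0$ and define
$$
  \bar k_1=\frac{2\theta b_1}{\varphi_1-2\varphi_2},\qquad
  \bar k_2=\frac{2\theta b_2}{\varphi_2-2\varphi_1},
$$
extended by zero outside the supports of $b_1$ and $b_2$. The right-hand sides of
\eqref{4.sub} are equal to $2\theta(H_i+g_i)$, while
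$$
  \Big(\theta-\frac12\Big)\varphi_i-\frac z2\varphi_i'-D_i\varphi_i''
  =2\theta H_i+\theta\varphi_i\le2\theta(H_i+g_i)-\frac\theta2g_i.
$$
The lemma follows with $\delta_*=\frac\theta2\min_ig_i(Z)$.
\end{proof}

Next, we show that the functions \eqref{3.sig} reproduce these rate coefficients
infinitely often as $t\to T$. For $j\in\N$, let
$$
  q_j=(2\pi j)^{-1/M},\qquad t_j=T-q_j,\qquad \rho_j=q_j^{M+1}.
$$
Given $L\ge1$, we set $s_j=L\rho_j^2$ and
$$
  \Sigma_j=\big\{(x,t):\ s_j\le s\le q_j\rho_j,\ |z|\le Z\big\},\quad\mbox{where }
  s=t-t_j,\quad z=\frac{x-\pi/2}{\sqrt s}.
$$
The ratio of the two time scales is $q_j\rho_j/s_j=2\pi j/L$.

\begin{lemma}\label{lem.rates}
Let $M\in\N$, $\delta>0$, and $\bar k_3:=5\delta$. There exist polynomials
$p_1,p_2,p_3$ that are positive on $\Sph^2$ and numbers $L$, $j_0$, $C$ such that the
functions $k_i=p_i(\omega)/R$ have the following property. For $j\ge j_0$, the set
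$\Sigma_j$ is contained in $(0,\pi)\times(t_j,t_{j+1})\subset\Sigma$, and on this set,
\begin{equation}\label{4.rates}
  |sk_i-\bar k_i(z)|\le2\delta\quad(i=1,2,3),\qquad R\le Cs,\qquad \rho\ge\rho_j/2.
\end{equation}
\end{lemma}

\begin{proof}
The inclusion holds for large $j$, since $(t_{j+1}-t_j)/\rho_j\to2\pi/M$ and
$q_j\to0$. Let $\Gamma(z)=(z^2,1-z^2,0)$. This vector never vanishes, and its direction
determines $z^2$. As $\bar k_i$ is even, the assignment
$\Gamma/|\Gamma|\mapsto|\Gamma|\bar k_i$, for $|z|\le Z$, defines a continuous
nonnegative function on a compact arc of $\Sph^2$. By the theorems of Tietze and
Weierstrass, there are polynomials $p_i>0$ on $\Sph^2$ such that the functions
$\widetilde p_i(V)=p_i(V/|V|)/|V|$ satisfy
$$
  |\widetilde p_i(\Gamma(z))-\bar k_i(z)|\le\delta\quad\mbox{for }|z|\le Z.
$$

In the following, $o(1)$ denotes terms that tend to zero as $j\to\infty$, uniformly on
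$\Sigma_j$. We have $y^2=z^2s(1+o(1))$ and $q_j-q=s-y^2=O(q_j\rho_j)$. This gives
$\rho=\rho_j(1+o(1))$ and
$$
  \Theta-2\pi j=\frac{M(s-y^2)}{\rho_j}(1+o(1))=O(q_j),\qquad
  \sigma=(s-y^2)(1+o(1)).
$$
With $V=(y^2,\sigma,\rho^2)$, it follows that $|V/s-\Gamma(z)|\le1/L+o(1)$. Now
$R=|V|$ and $sk_i=\widetilde p_i(V/s)$, and $\widetilde p_i$ is continuous on
$\R^3\setminus\{0\}$. Thus, \eqref{4.rates} holds for large $L$ and $j_0$.
\end{proof}

The pulses will be released by a reaction whose coefficient is a multiple of
$\rho^6/R^4$. The last lemma of this section bounds its effect on the reservoir.

\begin{lemma}\label{lem.tap}
There exists $C(M)>0$ such that for all $t\in(0,T)$,
$$
  \int_0^t\int_0^\pi\frac{1}{\sqrt{t-t'}}\,\frac{\rho^6}{R^4}(x,t')\,dxdt'\le C(M).
$$
\end{lemma}

\begin{proof}
All constants may depend on $M$, and $\approx$ means that the ratio of both sides lies
between two positive constants. For $l\in\N$, let $\hat q_l=(\pi l)^{-1/M}$,
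$\hat t_l=T-\hat q_l$, and $\hat\rho_l=\hat q_l^{M+1}$. Consider a point
$(x,t')\in\Sigma$. If $\Theta<\pi/2$, then $\rho^6/R^4\le\rho^{-2}\le C$. Otherwise,
$|\Theta-\pi l|\le\pi/2$ for some $l\ge1$. In this case, $\rho\approx\hat\rho_l$ and
$$
  |\sigma|\approx\hat\rho_l|\Theta-\pi l|\approx|q-\hat q_l|=|y^2-(t'-\hat t_l)|.
$$
Since $|y|\approx|x-\pi/2|$, we obtain
$R\approx(x-\pi/2)^2+|t'-\hat t_l|+\hat\rho_l^2$. Summation over $l$ and integration
in $x$ lead to
$$
  \int_0^\pi\frac{\rho^6}{R^4}(x,t')dx
  \le C+C\sum_{l=1}^\infty\frac{\hat\rho_l^6}{(|t'-\hat t_l|+\hat\rho_l^2)^{7/2}}.
$$
The convolution of $|t|^{-1/2}$ and $(1+|t|)^{-7/2}$ on $\R$ is bounded by
$C(1+|t|)^{-1/2}$. After rescaling, we see that the integral in the lemma is at most
$$
  C+C\sum_{l=1}^\infty\frac{\hat\rho_l}{(|t-\hat t_l|+\hat\rho_l^2)^{1/2}}.
$$
Each summand is at most one. The intervals $I_l=(\hat t_l,\hat t_{l+1})$ have length
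$|I_l|\approx\hat\rho_l\approx\hat\rho_{l+1}$. For all but at most three indices $l$,
one of the intervals $I_{l-1}$, $I_l$ lies between $t$ and $\hat t_l$. The $l$th
summand is then bounded by $C$ times the integral of $|t-t'|^{-1/2}$ over this
interval. Hence, the sum is at most $3+C\int_{\hat t_1}^T|t-t'|^{-1/2}dt'\le C$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The limit $t\to T$}\label{sec.limit}

Let $M\in\N$, let $k_1,k_2,k_3$ be given by Lemma \ref{lem.rates} with
$\delta=\delta_*/40$, and let $k_0=\delta_0\rho^6/R^4$ with $\delta_0>0$. Observe that
\begin{equation}\label{5.k}
  k_0=\delta_0\rho^{-2}\omega_3^4,\qquad k_i=\rho^{-2}\omega_3\,p_i(\omega),\quad
  i=1,2,3.
\end{equation}
We introduce three pairs of species $V_i,V_i'$, $i=0,1,2$. Both members of the $i$th
pair have the diffusion coefficient $D_i$, where $D_0=1$. They undergo the reactions
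\begin{equation}\label{5.reac}
\begin{aligned}
  V_0+V_i' &\rightleftharpoons V_0'+V_i &&\quad\mbox{with coefficient }k_0/2,\ i=1,2, \\
  V_1+2V_2' &\rightleftharpoons V_1'+2V_2 &&\quad\mbox{with coefficient }k_1/2, \\
  V_2+2V_1' &\rightleftharpoons V_2'+2V_1 &&\quad\mbox{with coefficient }k_2/2, \\
  V_i &\rightleftharpoons V_i' &&\quad\mbox{with coefficient }k_3/2,\ i=1,2.
\end{aligned}
\end{equation}
We look for concentrations of the form $V_i=1+v_i$, $V_i'=1-v_i$ and set
$$
  G(v_1,v_2)=\tfrac12\big((1+v_1)(1-v_2)^2-(1-v_1)(1+v_2)^2\big)=v_1-2v_2+v_1v_2^2.
$$
The six mass-action equations then reduce to $\LL_{D_i}v_i=F_i$, $i=0,1,2$, where
\begin{equation}\label{5.F}
\begin{aligned}
  F_0 &= -k_0(2v_0-v_1-v_2), \\
  F_1 &= k_0(v_0-v_1)-k_1G(v_1,v_2)+2k_2G(v_2,v_1)-k_3v_1, \\
  F_2 &= k_0(v_0-v_2)+2k_1G(v_1,v_2)-k_2G(v_2,v_1)-k_3v_2.
\end{aligned}
\end{equation}
We prescribe no-flux boundary conditions and the initial values $v_0=1/2$,
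$v_1=v_2=0$.

\begin{lemma}\label{lem.pump}
For sufficiently small $\delta_0>0$, this problem has a solution
$v\in C^\infty(\Sigma)$ with $0\le v_i<1$, and there is $c>0$ such that for all
large $j$,
\begin{equation}\label{5.flux}
  \int_{\Sigma_j}|F_0+F_1+F_2|\,dxdt\ge c\,j^{\theta-1-1/M}.
\end{equation}
\end{lemma}

\begin{proof}
{\em Step 1.} The coefficients are smooth, even, and $2\pi$-periodic in $x$. So we may
solve the problem on the circle, and the solution satisfies the no-flux conditions by
symmetry. On the cube $[0,1]^3$, we have $F_i\ge0$ if $v_i=0$ and $F_i\le0$ if $v_i=1$.
For the latter property, note that $G(1,v)=(1-v)^2$ and $G(v,1)=2(v-1)$. Therefore, the
cube is invariant and the solution is smooth on $\Sigma$. On each compact subinterval
of $[0,T)$, it holds that $F_i\le C(1-v_i)$, which implies that $v_i<1$.

The Neumann heat kernel of $(0,\pi)$ is bounded by $Ct^{-1/2}$ for $t\le T$. Since
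$F_0\ge-2k_0$, Duhamel's formula and Lemma \ref{lem.tap} give $v_0\ge1/2-C\delta_0$.
We fix $\delta_0$ such that
\begin{equation}\label{5.v0}
  v_0\ge1/4\quad\mbox{on }\Sigma.
\end{equation}

{\em Step 2.} We insert the function $v_0$ into $F_1$ and $F_2$ and regard them as
functions of $(x,t)$ and $(v_1,v_2)\in[0,1]^2$. Let $\chi:[1,\infty)\to[0,1]$ be smooth
with $\chi(1)=0$ and $\chi=1$ on $[2,\infty)$. For $0<\eta\le1/8$ and $j\ge j_0$, we
define on $\Sigma_j$
$$
  \underline v_i=A(s)\varphi_i^+(z),\qquad
  A(s)=\eta\,\chi\Big(\frac{s}{s_j}\Big)\Big(\frac{s}{s_j}\Big)^{\theta-1/2}\le\eta,
  \qquad i=1,2.
$$
We claim that for small $\eta$, independent of $j$,
\begin{equation}\label{5.sub}
  \LL_{D_i}\underline v_i\le F_i(\underline v_1,\underline v_2)
  \quad\mbox{wherever }\underline v_i>0.
\end{equation}

Denote the right-hand sides of \eqref{4.sub} by $\bar F_i(z)$. Where
$\underline v_i>0$, Lemma \ref{lem.sub} shows that
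\begin{equation}\label{5.aux1}
  \LL_{D_i}\underline v_i\le\frac{A}{s}(\bar F_i-\delta_*)
  +\frac{C\eta}{s_j}\mathbf 1_{\{s\le2s_j\}}.
\end{equation}
Next, we estimate $F_i(\underline v_1,\underline v_2)$ from below by means of
\eqref{4.rates}. As $0\le\varphi_i^+\le1$, replacing $sk_1$, $sk_2$ by $\bar k_1$,
$\bar k_2$ in the linear terms causes an error of at most $12\delta A/s$. The term with
$k_3$ is at most $7\delta A/s$, and the cubic terms are at most $C\eta^2A/s$.
Moreover, $v_0-\underline v_i\ge1/8$ by \eqref{5.v0}. Consequently,
\begin{equation}\label{5.aux2}
  F_i(\underline v_1,\underline v_2)\ge\frac{A}{s}\big(\bar F_i-19\delta-C\eta^2\big)
  +\frac{k_0}{8}.
\end{equation}
For $s\le2s_j$, \eqref{4.rates} yields
$k_0\ge c\delta_0\rho_j^6/s_j^4=c\delta_0L^{-3}/s_j$. Since $19\delta<\delta_*/2$,
inequality \eqref{5.sub} follows from \eqref{5.aux1} and \eqref{5.aux2} for small
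$\eta$.

{\em Step 3.} We show that $v_i\ge\underline v_i$ on $\Sigma_j$ for $i=1,2$. On
$[0,1]^2$, the function $G$ is nondecreasing in its first argument and nonincreasing in
its second one. Hence, $F_1$ is nondecreasing in $v_2$ and $F_2$ is nondecreasing in
$v_1$. Let $\lambda>0$ bound all derivatives $|\pa F_i/\pa v_k|$ on
$\Sigma_j\times[0,1]^2$. Suppose that the maximum of
$e^{-3\lambda t}(\underline v_i-v_i)$ over $\Sigma_j$ and $i=1,2$ is positive. At a
maximum point, $\underline v_i>0$. Thus, $s>s_j$, $|z|<Z$, and $\underline v_i$ is
smooth near this point. Using the maximality, \eqref{5.sub}, and the monotonicity, we
find there that
$$
  3\lambda(\underline v_i-v_i)\le\LL_{D_i}(\underline v_i-v_i)
  \le F_i(\underline v_1,\underline v_2)-F_i(v_1,v_2)\le2\lambda(\underline v_i-v_i),
$$
which is a contradiction.

{\em Step 4.} On $[0,1]^2$, we have $G(v_1,v_2)\le v_1$. Adding the expressions in
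\eqref{5.F} gives
$$
  F_0+F_1+F_2\le(k_1-k_3)v_1+(k_2-k_3)v_2.
$$
For $1\le z\le3$, we know that $\bar k_1=\bar k_2=0$ and $\bar k_3=5\delta$, so
$sk_1,sk_2\le2\delta$ and $sk_3\ge3\delta$ by \eqref{4.rates}. On this part of
$\Sigma_j$, Step 3 therefore implies that $F_0+F_1+F_2\le-\delta\underline v_1/s$.
Since $\varphi_1>0$ on $[1,3]$ and $dx=\sqrt s\,dz$, we obtain for large $j$
$$
  \int_{\Sigma_j}|F_0+F_1+F_2|\,dxdt
  \ge c\int_{2s_j}^{q_j\rho_j}\Big(\frac{s}{s_j}\Big)^{\theta-1/2}\frac{ds}{\sqrt s}
  =\frac{c\sqrt{s_j}}{\theta}\bigg(\Big(\frac{2\pi j}{L}\Big)^\theta-2^\theta\bigg).
$$
Because of $\sqrt{s_j}=\sqrt L\,(2\pi j)^{-1-1/M}$, this proves \eqref{5.flux}.
\end{proof}

The passage from the classical solution to arbitrary weak solutions rests on three
results of Fischer. The first one is \cite[Theorem 1]{Fis15}, and the other two are
proved in \cite{Fis17}.

\begin{lemma}[Fischer]\label{lem.fischer}
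Let $\Omega\subset\R^d$ be a bounded Lipschitz domain and $a_i>0$. Let $f$ be locally
Lipschitz continuous on $[0,\infty)^n$, with $f_i(u)\ge0$ if $u_i=0$ and
$\sum_if_i(u)\log u_i\le0$ on $(0,\infty)^n$. Let $u_i^0\ge0$ and
$u_i^0\log u_i^0\in L^1(\Omega)$. Then:

{\rm (a)} Problem \eqref{1.eq}-\eqref{1.bic} has a renormalized solution.

{\rm (b)} Every global weak solution is a renormalized solution.

{\rm (c)} If there is a solution that is smooth and positive on
$\overline\Omega\times[0,T)$, then every renormalized solution coincides with it a.e.\
in $\Omega\times(0,T)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $\theta$ be given by Lemma \ref{lem.sub} and choose $M\in\N$ with $M\theta-1\ge p$.
We take the 64 species from Lemma \ref{lem.real}. By this lemma and \eqref{5.k}, the
functions $k_0,\ldots,k_3$ are polynomials with nonnegative coefficients in their
concentrations. We add the six species $V_i,V_i'$, each of mass one, and the reactions
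\eqref{5.reac} with these polynomials as coefficients. The resulting system has 70
species and satisfies (H2) and (H3). The first 64 species enter \eqref{5.reac} only as
catalysts, so their equations are unchanged. Hence, Lemmas \ref{lem.real} and
\ref{lem.pump} together provide a smooth positive solution $u$ on $\Sigma$ that
satisfies the no-flux conditions. If $d\ge2$, we regard $u$ as a function that does not
depend on $x_2,\ldots,x_d$. The initial datum $u^0=u(\cdot,0)$ satisfies (H4).

The functions $F_0,F_1,F_2$ are the components of $f(u)$ that belong to $V_0,V_1,V_2$.
For $t$ close to $T$, let $j(t)$ be the largest $j$ with $t_{j+1}\le t$. Then
$j(t)\ge c(T-t)^{-M}$. The sets $\Sigma_j$ are disjoint, so \eqref{5.flux} shows that,
for some fixed $j_1$,
$$
  \int_0^t\int_\Omega|f(u)|\,dxds\ge c\sum_{j=j_1}^{j(t)}j^{\theta-1-1/M}
  \ge c\,j(t)^{\theta-1/M}\ge\frac{c}{(T-t)^{M\theta-1}}.
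$$
This proves (i). The assumptions of Lemma \ref{lem.fischer} follow from (H1), (H2), and
(H4). By parts (a) and (c), renormalized solutions exist and agree with $u$ on
$\Omega\times(0,T)$, which gives (ii). By part (b), a global weak solution would be a
renormalized solution whose reaction terms are integrable over $\Omega\times(0,T)$.
This contradicts (ii) and proves (iii).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{99}

\bibitem{AKT26} A.~Agresti, M.~Kniely, and B.~Q.~Tang. Global classical solutions by
transport noise for reaction-diffusion systems with entropy dissipation. Preprint,
2026. arXiv:2608.13332.

\bibitem{BDD26} H.~Bouton, L.~Desvillettes, and H.~Dietert. Simple proofs for the
existence of smooth solutions to a reaction-diffusion system modeling reversible
chemistry. Preprint, 2026. arXiv:2605.23709.

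\bibitem{CDF14} J.~A.~Ca\~nizo, L.~Desvillettes, and K.~Fellner. Improved duality
estimates and applications to reaction-diffusion equations. {\em Commun. Partial
Differ. Equ.} 39 (2014), 1185--1204.

\bibitem{CGV19} M.~C.~Caputo, T.~Goudon, and A.~Vasseur. Solutions of the 4-species
quadratic reaction-diffusion system are bounded and $C^\infty$-smooth, in any space
dimension. {\em Anal. PDE} 12 (2019), 1773--1804.

\bibitem{ChJu17} X.~Chen and A.~J\"ungel. Global renormalized solutions to
reaction-cross-diffusion systems. Preprint, 2017. arXiv:1711.01463. Published version
(with self-diffusion): {\em J. Differ. Equ.} 267 (2019), 5901--5937.

\bibitem{ChJu19} X.~Chen and A.~J\"ungel. Weak-strong uniqueness of renormalized
solutions to reaction-cross-diffusion systems. {\em Math. Models Methods Appl. Sci.}
29 (2019), 237--270.

\bibitem{DFPV07} L.~Desvillettes, K.~Fellner, M.~Pierre, and J.~Vovelle. Global
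existence for quadratic systems of reaction-diffusion. {\em Adv. Nonlinear Stud.}
7 (2007), 491--511.

\bibitem{FMT20} K.~Fellner, J.~Morgan, and B.~Q.~Tang. Global classical solutions to
quadratic systems with mass control in arbitrary dimensions. {\em Ann. Inst.
H.~Poincar\'e Anal. Non Lin\'eaire} 37 (2020),
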